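\documentclass{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Real}{Re}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\HH}{\mathsf H}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MR}{\mathrm{MU}_{\RR}}
\newcommand{\MO}{\mathrm{MO}}
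\newcommand{\et}{\text{\rm\'et}}
\newcommand{\sheaf}[1]{\mathscr{#1}}
\newcommand{\cs}[1]{\mathbf{#1}}
\newcommand{\defined}[1]{\underline{#1}}

\begin{document}

\title{The Riemann--Roch congruences on an arithmetic scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G40; 14C25; 14F42; 11R37.}

\begin{abstract}
We extend Hecke's theorem, that the different of a number field is a square in the class group, to every dimension and every modulus. If a polynomial in Chern classes is divisible by $m$ on all smooth projective complex varieties of dimension $d$, then it is divisible by $m$ in the Chow group of zero-cycles of every regular projective $\ZZ$-scheme of Krull dimension $d$. No prime is inverted, real points are allowed, and there are no other universal divisibilities. For example, $c_1^2+c_2$ is divisible by $12$ on an arithmetic surface. The proof lifts the Artin symbol to an \'etale form of algebraic cobordism. An appendix describes the topology used to treat real points.
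\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a connected regular scheme of Krull dimension $d$, projective over $\ZZ$. Thus $X$ is either flat over $\ZZ$ or a smooth variety over a finite field. Write $T_X$ for its virtual tangent bundle over $\ZZ$. Fix vector bundles $V_1,\ldots,V_s$ on $X$ (possibly none), of ranks $r_1,\ldots,r_s$. Let $Q$ be a polynomial with integer coefficients, homogeneous of degree $d$, in the Chern classes of $T_X$ and the $V_i$. Its value $Q[X]$ lies in the Chow group $\CH_0(X)$, which is finite in the flat case.

The same polynomial takes an integer value on every smooth projective complex $d$-fold with bundles of these ranks. Such integers satisfy congruences, and by Stong \cite{Stong} and Hattori \cite{Hattori} all of them come from the Riemann--Roch formula. The first is that $c_1$ is even on a curve. When $X$ is the spectrum of a ring of integers, $\CH_0(X)$ is the class group and $-c_1$ is the class of the different, which is even by a theorem of Hecke \cite[Satz 176]{Hecke}. Here we determine all divisibilities of Hecke's kind.

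\begin{mainthm}
Fix $d$, the ranks $r_i$, the polynomial $Q$, and a positive integer $m$. The following are equivalent.
\begin{enumerate}
\item $Q$ is divisible by $m$ on every smooth projective complex variety of dimension $d$, with any bundles of ranks $r_i$.
\item $Q[X]\in m\cdot\CH_0(X)$ for every $X$ and $V_1,\ldots,V_s$ as above.
\end{enumerate}
\end{mainthm}

For example, let $X$ be a regular semistable curve over a ring of integers, with relative dualizing sheaf $\omega$, and let $\delta$ be the sum of the singular points of its fibres. Then
$$c_1(\omega)^2+\delta\in 12\cdot\CH_0(X).$$
Mumford's formula $12\lambda=\kappa+\delta$ \cite{Mumford} gives this divisibility after pushing forward to the class group of the base. We find that it holds on $X$ itself, and so it constrains the Frobenius elements of the nodes in unramified abelian covers of $X$.

The theorem is arithmetic in nature: its analogue over a general field fails already for curves \cite{FST}. For curves over finite fields it is the existence of a rational theta characteristic \cite{Atiyah}. Esnault \cite{Esnault} has studied whether a divisibility given by Riemann--Roch persists in $\CH_0$, for line bundles on abelian varieties over finite fields. Wu formulas modulo $2$ over finite fields are due to Feng \cite{Feng} and Carmeli--Feng \cite{CF}.

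The closest earlier work is the generalized Hecke theorem of Carmeli, Shusterman, and Zehavi \cite{CSZ}. For regular projective flat schemes over a ring of $S$-integers \emph{in which $2$ is invertible}, they prove congruences \emph{modulo $2$} among Chern classes in \'etale cohomology, up to an archimedean ideal. We take from them the view that Hecke's theorem is the first in a family of universal congruences. Our theorem treats all prime powers, keeps the fibre at every prime, and has no archimedean error term. It concerns only zero-cycles, and we do \textbf{not} recover the relations of \cite{CSZ} in other cohomological degrees.

Prime powers require cobordism in place of Steenrod operations. \'Etale cobordism away from the residue characteristics goes back to Quick \cite{Quick}. To work at the residue characteristic we use the Hopkins--Morel isomorphism over $\ZZ$, proved in a recent preprint of Bachmann and Hopkins \cite{BH}. It enters only through Theorem \ref{Slices}.

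\subsection*{Guiding ideas}

Three observations shape the proof.
\begin{enumerate}
\item Divisibility by $n$ in $\CH_0(X)$ is tested on cyclic covers of degree $n$. In topology, a stably complex $(2d+1)$-manifold with such a cover has the Chern numbers of a $2d$-manifold, modulo $n$.
\item One should push forward all the way to $\Spec(\ZZ)$. There, Minkowski's theorem removes the obstructions to using the topological statement.
\item The real place should carry the fixed points of complex conjugation, and not only its homotopy fixed points.
\end{enumerate}

\section*{Notation}
\begin{description}
\item[$n$] A power $p^r>1$ of a prime $p$.
\item[$G$] The group $\ZZ/n$.
\item[$S$] The scheme $\Spec(\ZZ)$.
\item[$\jmath$] The open immersion of the locus where $p$ is invertible.
\item[$P$] A projective space $\PP^N_\ZZ$, with structure map $f\colon P\to S$.
\item[$L$] The Lazard ring, graded by $L_d=\pi_{2d}\MU$.
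\item[$E\{k\}$] The suspension $\Sigma^{2k,k}E$ of a motivic spectrum $E\in\SH(S)$.
\item[{$E[U]$}] The spectrum of sections of $E$ over a smooth $S$-scheme $U$.
\item[{$E_X[P]$}] The fibre of $E[P]\to E[P\smallsetminus X]$, for $X$ closed in $P$.
\item[$E^P$] The motivic spectrum $f_\ast f^\ast E$.
\item[$\sigma$, $\rho$] The sign representation of $C_2$, and $1+\sigma$.
\item[$\pi_WA$] The equivariant homotopy group of a genuine $C_2$-spectrum $A$, in the virtual representation $W$.
\item[$A^e$, $\Phi A$] Its underlying spectrum with $C_2$-action, and its geometric fixed points.
\end{description}
All sheaves of spectra are hypercomplete.

\section{Chern cycles}

Let $\MGL\in\SH(S)$ be algebraic cobordism, and let $\HH$ be Spitzweck's motivic cohomology spectrum \cite{Sp1}. We begin with the results about them that we quote.

\subsection{Slices and Tate twists}

Bachmann and Hopkins \cite{BH} prove that the quotient of $\MGL$ by polynomial generators of $L$ is $\HH$, over any base. (After inverting the residue characteristics, this is due to Hopkins--Morel, Hoyois \cite{Hoyois}, and Spitzweck.) By \cite[Theorem 3.1 and the proof of Corollary 5.9]{Sp2}, it has the following consequence.

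\begin{thm}
\label{Slices}
There is a tower $\cdots\to M_1\to M_0=\MGL$ in $\SH(S)$ with $M_k/M_{k+1}\simeq\HH\{k\}\otimes L_k$. The Nisnevich sheafification of $U\mapsto\pi_t\left(M_k\{c\}[U]\right)$ vanishes for $t<c+k-1$.
\end{thm}

For $w\geq0$, let $\Lambda(w)$ be the \'etale sheafification of $U\mapsto(\Sigma^{0,w}\HH/n)[U]$, viewed as a complex of sheaves on smooth $S$-schemes. For $w<0$, define $\Lambda(w)=\jmath_!\mu_n^{\otimes w}$.

\begin{thm}
\label{Twists}
We have $\Lambda(0)=\ZZ/n$, and $\Lambda(1)$ is the fibre of $n\colon\mathbb G_m\to\mathbb G_m$. For $w\geq0$, the complex $\Lambda(w)$ has cohomology in degrees $0,\ldots,w$, and equals $\mu_n^{\otimes w}$ where $p$ is invertible. For $q\geq0$, the powers of the hyperplane class give an equivalence
\begin{equation}
\label{PBF}
\bigoplus_{i=0}^N\Lambda(q-i)[-2i]\xrightarrow{\sim}Rf_\ast\Lambda(q).
\end{equation}
\end{thm}

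The first assertions are due to Geisser \cite{Geisser}. His description identifies $\Lambda(w)$ with the $p$-adic \'etale Tate twist of Sato \cite{Sato1}, and hence with the syntomic complex \cite{BM}. The products agree, since the product away from $p$ extends uniquely \cite[\S4.2]{Sato1}. Formula \eqref{PBF}, negative weights included, is in \cite[\S4]{Sato2} and \cite[\S9.1]{BL}.

\subsection{The Chern cycle of a cobordism class}
\label{ChernSection}

Let $\ZZ[b]=\ZZ[b_1,b_2,\ldots]$, with $b_i$ of degree $i$ and $b_0=1$. Let $V\mapsto b(V)$ be the multiplicative characteristic class whose value on a line bundle is $\sum_ib_ic_1^i$. The coefficients of $b(-T)$ form a basis for the integer polynomials in the Chern classes of $T$. The map $[W]\mapsto\int_Wb(-T_W)$ identifies $L_d$ with a subgroup of finite index in $\ZZ[b]_d$.

We use the theory of oriented spectra from \cite{Deglise, DJK}. The Hurewicz map is a map of ring spectra
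$$h\colon\MGL\to\HH\wedge\MGL=\bigoplus_I\HH\{|I|\}\,b^I.$$
Both $\MGL$ and $\HH$ have pushforwards $f_\ast\colon E^P\to E\{-N\}$, and they satisfy the Riemann--Roch formula
\begin{equation}
\label{RR}
h(f_\ast y)=f_\ast\left(h(y)\cdot b(-T_P)\right).
\end{equation}
This is an identity between homotopy classes of maps of spectra, since both sides are $\MGL$-linear and $\MGL^P$ is a free module.

For a closed subset $X\subset P$, the localization theorem for cycle complexes \cite{Levine, Geisser} and the comparison in \cite{Sp1} give
$$\pi_0\,\HH\{N+1\}_X[P]=\CH_0(X).$$

\begin{definition}
Suppose that $c,d\geq0$ and $c+d=N+1$. For $\alpha\in\pi_0\,\MGL\{c\}_X[P]$, the \defined{Chern cycle}
$$z(\alpha)\in\CH_0(X)\otimes\ZZ[b]_d$$
is the part of $h(\alpha)\cdot b(-T_P)$ of degree $d$ in the variables $b_i$.
\end{definition}

Suppose that $X$ is regular and connected, of dimension $d$, with normal bundle $\nu$ of rank $c$. Then $T_X=T_P|_X-\nu$. There is a fundamental class $[X]\in\pi_0\,\MGL\{c\}_X[P]$, and $h[X]=b(\nu)\cdot[X]_\HH$. More generally, for a monomial $c_J$ in the $\MGL$-valued Chern classes of bundles on $X$,
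\begin{equation}
\label{ChernFormula}
h(c_J\cdot[X])\cdot b(-T_P)=h(c_J)\cdot b(-T_X)\cdot[X]_\HH.
\end{equation}
A Chern polynomial of degree $d$, applied to $[X]_\HH$, gives the usual zero-cycle class. (By the splitting principle and prime avoidance, both are computed from finite complete intersections in a flag bundle over $X$. The class of a local one lies in a group isomorphic to $\ZZ$, and it is the length, as one sees rationally from the Koszul complex.)

\subsection{Covers}

\begin{definition}
A \defined{split cover} of a scheme $X$ of finite type over $\ZZ$ is an \'etale $G$-torsor $\chi$ whose fibre over every point of $X(\RR)$ is trivial. For a closed point $x$, write $\chi(x)\in G$ for its Frobenius element, and extend linearly to zero-cycles.
\end{definition}

The next three sections prove the following theorem. That $\chi$ descends to $\CH_0(X)$ is Artin reciprocity, and also follows from Proposition \ref{Artin}.

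\begin{thm}
\label{Key}
Let $X\subset P$ be closed, let $\chi$ be a split cover of $X$, and let $\alpha\in\pi_0\,\MGL\{c\}_X[P]$. Let $\lambda\colon\ZZ[b]_d\to\ZZ$ be a linear form with $\lambda(L_d)\subset n\ZZ$. Then $\chi\left(\lambda\,z(\alpha)\right)=0$.
\end{thm}

\section{The bordism of a cyclic group}

This section is topological. Let $\MR$ be Real bordism, and let $H\ZZ$ be the Eilenberg--Mac Lane spectrum of the constant Mackey functor. Give $BG$ the trivial action of $C_2$. Fix a map $\lambda\colon\MR\to\Sigma^{d\rho}H\ZZ$ whose underlying homomorphism $L_d\to\ZZ$ has image in $n\ZZ$. Its product with the tautological class in $H^1(BG,\ZZ/n)$ is a map
$$\phi_0\colon\MR\wedge BG_+\to\Sigma^{d\rho+1}H\ZZ/n.$$

\subsection{Complex bordism}

\begin{proposition}
\label{Complex}
The underlying map of $\phi_0$ is zero on $\MU_{2d+1}(BG)$.
\end{proposition}
\proof
View $BG$ as the circle bundle of $\OO(n)$ over $\CC P^\infty$. Since $\MU_{2d+1}(\CC P^\infty)=0$, the Gysin map $\MU_{2d}(\CC P^\infty)\to\MU_{2d+1}(BG)$ is surjective. Hence the target is generated by the circle bundles $M\to W\times\CC P^k$, with $[W]\in L_{d-k}$; these are the generators of Conner and Floyd \cite{ConnerFloyd}.

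By the Thom isomorphism, $\lambda$ is a polynomial in the Chern classes of the stable tangent bundle. For $M$, this bundle is pulled back from $W\times\CC P^k$. The tautological class integrates to $\pm1$ along the fibres. Therefore $\phi_0[M]=\pm\lambda[W\times\CC P^k]=0$ in $\ZZ/n$.
\qed

\subsection{Real bordism}

We use part of the gap in the homotopy of $\MR$ \cite{HuKriz, HHR}:
\begin{equation}
\label{Gap}
\pi_{k\rho-1}\MR=\pi_{k\rho-3}\MR=0\quad\text{for all }k\in\ZZ.
\end{equation}
(The slices of $\MR$ are sums of spectra $\Sigma^{j\rho}H\ZZ$. For $l>0$, the orbit space $S^{l\rho}/C_2\simeq\Sigma^{l+1}\RR P^{l-1}$ has no reduced cohomology in degrees at most $3$.)

For any $C_2$-spectrum $A$, the cofibre sequence $C_{2+}\to S^0\to S^\sigma$ gives an exact sequence
\begin{equation}
\label{Transfer}
\pi_{\dim W}A^e\xrightarrow{\mathrm{tr}}\pi_WA\to\pi_{W-\sigma}A.
\end{equation}
Call a $C_2$-spectrum \defined{even} if it is built by successively attaching cells of the forms $S^{j\rho}$ and $C_{2+}\wedge S^{2j}$.

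\begin{lemma}
\label{Even}
Let $Z\to Y\to Y'$ be a cofibre sequence, with $Y$ and $Y'$ even and with $\MU_\ast(Z^e)$ concentrated in even degrees. Then for all $k$, the group $\pi_{k\rho-3}(\MR\wedge Z)$ is zero, and $\pi_{k\rho-4}(\MR\wedge Z)$ consists of transfers.
\end{lemma}
\proof
By \eqref{Gap} and the evenness of $\pi_\ast\MU$, the groups $\pi_{k\rho-1}$ and $\pi_{k\rho-3}$ vanish on $\MR\wedge Y$ and $\MR\wedge Y'$. Since $k\rho-2-\sigma=(k-1)\rho-1$, the sequence \eqref{Transfer} shows that $\pi_{k\rho-2}(\MR\wedge Y')$ consists of transfers. This group surjects onto $\pi_{k\rho-3}(\MR\wedge Z)$, which therefore consists of transfers from $\MU_{2k-3}(Z^e)=0$. The last assertion follows from \eqref{Transfer}, since $k\rho-4-\sigma=(k-1)\rho-3$.
\qed

\begin{proposition}
\label{RealProp}
The map $\phi_0$ is zero on $\pi_W$, for $W=(d-1)\rho+3\sigma=(d+2)\rho-3$.
\end{proposition}
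\proof
The target is $\widetilde H^2(S^{2\sigma}/C_2,\ZZ/n)=\ZZ/n$, and restriction to the underlying spectrum is multiplication by $2$. So for odd $n$ the result follows from Proposition \ref{Complex}. Assume that $n$ is even.

Let $Y=\CC P^\infty\times\CC P^\infty$, with $C_2$ exchanging the factors, and let $\ell_1,\ell_2$ be the tautological line bundles. The exchange acts antilinearly on $\eta=\ell_1\otimes\bar\ell_2$, and linearly on $\xi=(\ell_1\otimes\ell_2)^{n/2}$. Over a fixed point, the fibre of $\eta$ is $\rho$ and the fibre of $\xi$ is a trivial representation of dimension $2$. The product cells $\CC^i\times\CC^j$ of $Y$ are exchanged freely when $i\neq j$, and are copies of $2i\rho$ when $i=j$. Hence the suspension spectra and Thom spectra
$$Y_+,\qquad Y^\eta,\qquad\Sigma^{-2}Y^\xi,\qquad\Sigma^{-2}Y^{\xi\oplus\eta}$$
are even.

Let $K$ be the circle bundle of $\eta$ over $Y$, and let $D$ be the circle bundle of $\xi$ over $K$. The underlying space of $K$ is equivalent to $\CC P^\infty$. We have cofibre sequences
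$$K_+\to Y_+\to Y^\eta,\qquad K^\xi\to Y^\xi\to Y^{\xi\oplus\eta},\qquad D_+\to K_+\to K^\xi.$$
By the first two, Lemma \ref{Even} applies to $K_+$ and to $\Sigma^{-2}K^\xi$. Thus $\pi_W(\MR\wedge K_+)=0$, and $\pi_{W+1}(\MR\wedge K^\xi)$ consists of transfers. By the third, $\pi_W(\MR\wedge D_+)$ consists of transfers.

The fixed locus of $K$ is two copies of $\CC P^\infty$, so that of $D$ is two copies of $BG$. The inclusion $BG\to D$ of one copy is an equivalence of underlying spaces. It follows that every element of $\pi_W(\MR\wedge BG_+)$ is the sum of a transfer and a boundary $\partial w$, where
$$w\in\pi_{W+1}(\MR\wedge D/BG).$$
Proposition \ref{Complex} shows that $\phi_0$ kills transfers. As $\phi_0$ factors through $\lambda\wedge BG_+$, it remains to prove that $\lambda(w)=0$ in $\pi_{W+1}(\Sigma^{d\rho}H\ZZ\wedge D/BG)$.

The underlying space of $D/BG$ is contractible, so these groups are computed by geometric fixed points. The fixed part of $W+1$ has dimension $d$. Recall that $\Phi\MR=\MO$, and that $\Phi H\ZZ$ is connective with $\pi_0=\ZZ/2$. The map $w\mapsto\lambda(w)$ is therefore
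$$\MO_d(BG)\to\pi_0(\Phi H\ZZ\wedge BG_+)=\pi_0\Phi H\ZZ=\ZZ/2,$$
and it factors through $\Phi\lambda\colon\pi_d\MO\to\ZZ/2$. The ring $\pi_\ast\MO$ is generated by the real loci of projective spaces and Milnor hypersurfaces, so $\pi_{d\rho}\MR\to\pi_d\MO$ is surjective. On $\pi_{d\rho}\MR$, the map $\lambda$ takes values in $n\ZZ\subset2\ZZ$. Hence $\Phi\lambda$ is zero on $\pi_d\MO$.
\qed

\section{Compactified sheaves}

\subsection{Definition and examples}

For a sheaf of spectra $\sheaf F$ on $S_{\et}$, write $\sheaf F_\CC$ for its stalk at $\Spec(\CC)$, with the action of complex conjugation.

\begin{definition}
A \defined{compactified sheaf} is a triple $\cs F=(\sheaf F,F,\iota)$, where $\sheaf F$ is a sheaf of spectra on $S_{\et}$, where $F$ is a genuine $C_2$-spectrum, and where $\iota\colon\sheaf F_\CC\to F^e$ is a map of spectra with $C_2$-action. Its \defined{global sections} are
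$$\Gamma(\cs F)=\Gamma(S,\sheaf F)\times_{F^{hC_2}}F^{C_2}.$$
\end{definition}

Compactified sheaves form a stable $\infty$-category on which $\Gamma$ is exact. We omit $\iota$ from the notation.

Let $\Real$ be base change to $\RR$ followed by equivariant Betti realization \cite{HO}. It is symmetric monoidal and preserves colimits. It sends a smooth scheme $U$ to $U(\CC)$, the sphere $S^{2,1}$ to $S^\rho$, and the spectra $\MGL$ and $\HH$ to $\MR$ and $H\ZZ$. For $E\in\SH(S)$, let $E_{\et}$ be the \'etale sheafification of $U\mapsto E[U]$. Realization gives maps
\begin{equation}
\label{Realization}
E[U]\to\Map(U(\CC)_+,\Real E)^{C_2}\to\Map(U(\CC)_+,\Real E)^{hC_2}.
\end{equation}
The last term is an \'etale sheaf in $U$ (Lemma \ref{Descent}), so the composite factors through $E_{\et}$. Thus each smooth $g\colon U\to S$ gives a compactified sheaf
$$\cs R(U,E)=\left(g_\ast E_{\et},\ \Map(U(\CC)_+,\Real E)\right).$$

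The most important example is
$$\cs T=\cs R(S,\Sigma^{3,1}\HH/n)=(\Lambda(1)[3],\,T),\qquad T=\Sigma^{2+\sigma}H\ZZ/n.$$
Here $\iota$ is an equivalence, and $T^{C_2}$ has homotopy only in degrees $2$ and $3$. Hence $\pi_0\Gamma(\cs T)$ is the compactly supported cohomology group $H_c^3(S,\Lambda(1))$. Class field theory \cite[II.2.6]{Milne} gives $H_c^2(S,\mathbb G_m)=0$ and $H_c^3(S,\mathbb G_m)=\QQ/\ZZ$, compatibly with the local invariants. Therefore
\begin{equation}
\label{Trace}
\pi_0\Gamma(\cs T)=\ZZ/n.
\end{equation}

\subsection{A criterion for vanishing}

\begin{proposition}
\label{Criterion}
Let $\phi\colon\cs F=(\sheaf F,F)\to\cs T$ be a map of compactified sheaves. Assume the following.
\begin{enumerate}
\item $H^t(S,\pi_t\sheaf F)=0$ for $t=0,1,2$.
\item The map $\pi_3F^e\to\pi_3T^e$ is zero.
\item The map $\pi_{3\sigma}F\to\pi_{3\sigma}T$ is zero.
\end{enumerate}
Then $\phi$ is zero on $\pi_0\Gamma(\cs F)$.
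\end{proposition}
\proof
For a spectrum $A$ with $C_2$-action, write $A^h$ for the associated cofree $C_2$-spectrum, whose fixed points are $A^{hC_2}$. Let $\cs F'=(\tau_{\geq3}\sheaf F,F')$ be the fibre of the natural map
$$\cs F\to\left(\tau_{\leq2}\sheaf F,\ (\tau_{\leq2}F^e)^h\right).$$
The global sections of the target are $\Gamma(S,\tau_{\leq2}\sheaf F)$, and their $\pi_0$ vanishes by (1). So $\pi_0\Gamma(\cs F')\to\pi_0\Gamma(\cs F)$ is surjective. The construction is functorial, and $\cs T'=(\mu_n[3],T)$. It suffices to show that $\phi'\colon\cs F'\to\cs T'$ is zero on $\pi_0\Gamma$.

Let $C$ be the fibre of $T\to(T^e)^h$. We have a fibre sequence
$$(0,C)\to\cs T'\to\left(\mu_n[3],(T^e)^h\right).$$
Both $\tau_{\geq3}\sheaf F$ and $(F')^e=\tau_{\geq3}F^e$ are $3$-connective, while $\mu_n[3]$ and $T^e$ are concentrated in degree $3$. Hence the space of maps from $\cs F'$ to the last term is discrete, and is a subset of
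$$\Hom(\pi_3\sheaf F,\mu_n)\times\Hom(\pi_3F^e,\pi_3T^e).$$
The second component of the map induced by $\phi'$ is zero by (2). The first component is then zero on the stalk at $\CC$, and hence zero, since a section of $\mu_n$ over an \'etale $S$-scheme is determined by its generic values. So $\phi'$ factors through $(0,C)$. This gives a map $\theta\colon F'\to C$ lifting $F'\to T$. As $\Gamma(0,C)=C^{C_2}$, it suffices to show that $\theta$ is zero on $\pi_0F'$.

The unit sphere $S(3\sigma)$ has free cells of dimension at most $2$, and $(F')^e$ is $3$-connective. By the cofibre sequence $S(3\sigma)_+\to S^0\to S^{3\sigma}$, every element of $\pi_0F'$ is the restriction of some $y\in\pi_{3\sigma}F'$. The image of $\theta(y)$ in $\pi_{3\sigma}T$ is zero by (3). But $\pi_{3\sigma}C\to\pi_{3\sigma}T$ is injective, since $\pi_{3\sigma+1}(T^e)^h=0$ for reasons of dimension. Thus $\theta(y)=0$.
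\qed

\subsection{The sheaf associated to cobordism}
\label{CobSheaf}

The spectrum $\Sigma^\infty BG$ is $p$-complete. Its homology is $\ZZ/n$ in each positive odd degree $2l+1$, where an automorphism $a\in(\ZZ/n)^\times$ acts by $a^{l+1}$. Let $B$ be the summand on which the group $\mu_{p-1}(\ZZ_p)$ acts by its tautological character. Then
$$H_{2l+1}(B,\ZZ)=\ZZ/n\quad\text{for }l\geq0\text{ divisible by }p-1,$$
and the other homology groups of $B$ vanish. When $p=2$, we have $B=\Sigma^\infty BG$. The tautological class in $H^1(BG,\ZZ/n)$ factors through $B$, and it gives a map of $\HH$-modules
$$\beta\colon\HH\wedge B\to\Sigma\HH/n.$$

\begin{proposition}
\label{Minkowski}
Let $c\geq0$ and $\sheaf F=f_\ast(\MGL\{c\}\wedge B)_{\et}$. Then $H^t(S,\pi_t\sheaf F)=0$ for $t=0,1,2$.
\end{proposition}
\proof
Call a sheaf of spectra on $S_{\et}$ \defined{good} if
\begin{itemize}
\item its $\pi_0$ is zero;
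\item its $\pi_1$ is a finite successive extension of sheaves $\ZZ/p$ and $\jmath_!\ZZ/p$;
\item its $\pi_2$ is a torsion sheaf supported at $p$.
\end{itemize}
A good sheaf satisfies the conclusion. Indeed, $H^1(S,\ZZ/p)=0$ by Minkowski's theorem. Then $H^1(S,\jmath_!\ZZ/p)=0$, as $H^0(S,\ZZ/p)\to H^0(\FF_p,\ZZ/p)$ is surjective. And $\FF_p$ has cohomological dimension $1$.

An extension of good sheaves is good. For the $\pi_1$ of a good sheaf has no nonzero section supported at $p$, so the connecting map from $\pi_2$ to $\pi_1$ is zero.

Every \'etale $S$-scheme is covered by affine ones $U$ without real points. The schemes \'etale of finite type over $P\times U$ have $p$-cohomological dimension at most $2N+3$. Thus $f_\ast$ lowers connectivity by at most $2N+3$ on sheaves with $p$-primary torsion homotopy. By Theorem \ref{Slices}, the sheaf $f_\ast(M_k\{c\}\wedge B)_{\et}$ is $3$-connective, hence good, for large $k$. By the same theorem, it remains to treat $f_\ast(\HH\{q\}\wedge B)_{\et}$ for $q\geq0$.

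The spectrum $\HH\wedge B$ is the sum of the spectra $\Sigma^{2l+1}\HH/n$, over $l\geq0$ divisible by $p-1$. The terms with $l$ large together contribute a $3$-connective sheaf. By \eqref{PBF}, each of the others contributes a finite sum of sheaves
$$\Lambda(w)[2w+2l+1],\qquad w\in\ZZ.$$
If $w\geq1$, this sheaf has homotopy in degrees at least $w+2l+1\geq2$. Its $\pi_2$ is nonzero only when $w=1$ and $l=0$, and then it is $\mathbb G_m/n$, which is supported at $p$. If $w\leq0$, there is only one homotopy sheaf, in odd degree. That degree is $1$ when $w=-l$, and then $p-1$ divides $w$. In this case $\mu_p^{\otimes w}\cong\ZZ/p$, so $\Lambda(w)$ is a successive extension of copies of $\ZZ/p$ (if $w=0$) or of $\jmath_!\ZZ/p$ (if $w<0$). All of these sheaves are good.
\qed

\section{The class associated to a cover}

In this section, fix a closed subset $X\subset P$ and a split cover $\chi$ of $X$.

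\subsection{Multiplication by the cover}

For $E\in\SH(S)$ and $U$ \'etale over $P$, we have
$$\Gamma\cs R(U,E)=E_{\et}[U]\times_{\Map(U(\CC)_+,\Real E)^{hC_2}}\Map(U(\CC)_+,\Real E)^{C_2}.$$
By Lemma \ref{Descent}, this is a sheaf in $U$ for the split topology of the appendix. By \eqref{Realization}, it receives a natural map from $E[U]$. Apply this to $E\wedge B$. Lemma \ref{Product} then gives a homomorphism
$$\pi_0E_X[P]\to\pi_0\Gamma\cs R(P,E\wedge B),\qquad\alpha\mapsto\alpha\cdot\chi.$$
It factors through sections with support in $X$. If $\alpha$ comes from a class supported on a closed subset $X'\subset X$, then $\alpha\cdot\chi$ may be computed from that class and $\chi|_{X'}$.

This homomorphism is natural for maps $P_+\wedge E\to E'$ in $\SH(S)$. Indeed, such a map induces $E[U]\to E'[U]$ by means of the graph $U\to P\times U$. Since $\Real$ is symmetric monoidal, it acts compatibly on all the terms of \eqref{Realization}, and so it induces $\cs R(U,E)\to\cs R(U,E')$.

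\subsection{Zero-cycles}

Let $A=\HH\{N+1\}$. The natural map
$$\cs R\left(S,(\Sigma A/n)^P\right)\to\cs R(P,\Sigma A/n)$$
is an equivalence. On the first component this is \eqref{PBF} with $q=N+1$, where only positive weights occur. On the second it holds because $P_+$ is dualizable in $\SH(S)$. Composing $\beta$, the inverse of this equivalence, and $f_\ast\colon(\Sigma A/n)^P\to\Sigma^{3,1}\HH/n$, we obtain a map
$$\mathrm{Tr}\colon\cs R(P,A\wedge B)\to\cs T.$$

\begin{proposition}
\label{Artin}
For $z\in\CH_0(X)=\pi_0A_X[P]$, we have $\mathrm{Tr}(z\cdot\chi)=\pm\chi(z)$ under \eqref{Trace}. The sign depends only on conventions.
\end{proposition}
\proof
We may assume that $X$ is a closed point $x$, lying over a prime $v$, and that $z=[x]$. The schemes $P$ and $P\smallsetminus x$ have the same complex points, so sections supported at $x$ are computed in \'etale cohomology. After applying $\beta$, the class $z\cdot\chi$ comes from the cup product of $\chi\in H^1(x,\ZZ/n)$ with the cycle class in $H_x^{2N+2}(P,\Lambda(N+1))$.

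Write $g\colon x\to S$ and $i\colon\Spec(\FF_v)\to S$. The cycle class, followed by the pushforward, is a map $g_\ast\ZZ/n\to\Lambda(1)[2]$. We have $Ri^!\mathbb G_m=\ZZ[-1]$, so that $Ri^!\Lambda(1)[2]=\ZZ/n$; this holds also for $v=p$. Our map therefore comes from a homomorphism of sheaves $g_\ast\ZZ/n\to i_\ast\ZZ/n$. Over the strict henselization at $v$, each point above $x$ lies on a section of $P$, and its class pushes forward to the class of the closed point. Hence the homomorphism is the sum over these points, and on $H^1$ it is the corestriction.

Finally, the map
$$H^1(\FF_v,\ZZ/n)=H_v^3(S,\Lambda(1))\to H_c^3(S,\Lambda(1))=\ZZ/n$$
takes an unramified character to the local invariant of its cup product with a uniformizer. Up to sign, this is its value on Frobenius. The value of the corestriction of $\chi$ on the Frobenius of $\FF_v$ is $\chi(x)$.
\qed

\subsection{Cobordism classes}

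We now prove Theorem \ref{Key}. The form $\lambda$ extends by zero to the other degrees of $\ZZ[b]$, and defines a map of $\HH$-modules $\lambda\colon\HH\wedge\MGL\to\HH\{d\}$. The formula
$$\psi(y)=\lambda\left(h(y)\cdot b(-T_P)\right)$$
defines a map $\psi\colon P_+\wedge\MGL\{c\}\to A$, and $\psi(\alpha)=\lambda\,z(\alpha)$. Consider the composite
$$\phi\colon\cs F=\cs R(P,\MGL\{c\}\wedge B)\xrightarrow{\psi}\cs R(P,A\wedge B)\xrightarrow{\mathrm{Tr}}\cs T.$$
By naturality and Proposition \ref{Artin},
\begin{equation}
\label{Value}
\phi(\alpha\cdot\chi)=\pm\chi\left(\lambda\,z(\alpha)\right).
\end{equation}

We check the hypotheses of Proposition \ref{Criterion}. Hypothesis (1) is Proposition \ref{Minkowski}. Next, \eqref{RR} gives $f_\ast\circ\psi=\lambda h\circ f_\ast$. Since $c-N=1-d$, the second component of $\phi$ factors as
$$F=\Real\left(\MGL\{c\}^P\wedge B\right)\xrightarrow{f_\ast}\Sigma^{(1-d)\rho}\MR\wedge B\to\Sigma^{\rho+1}H\ZZ/n=T.$$
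The last arrow is a suspension of the map $\phi_0$ attached to $\Real(\lambda h)$, restricted to the summand $\MR\wedge B$ of $\MR\wedge BG_+$. The underlying homomorphism of $\Real(\lambda h)$ is $\lambda|_{L_d}$, which has image in $n\ZZ$. So Hypothesis (2) follows from Proposition \ref{Complex}, and Hypothesis (3) from Proposition \ref{RealProp}.

Thus $\phi$ vanishes on $\pi_0\Gamma(\cs F)$, and Theorem \ref{Key} follows from \eqref{Value}. \qed

\section{Divisibility}

\subsection{Class field theory}

Now let $X$ be connected, regular, and projective over $\ZZ$, and choose an embedding $X\subset P$. We recall two consequences of unramified class field theory \cite{KS1, Saito, KS2}.
\begin{itemize}
\item The group $\CH_0(X)$ is finitely generated.
\item Every homomorphism $\CH_0(X)\to\ZZ/n$ has the form $z\mapsto\chi(z)$, for a split cover $\chi$ of $X$.
\end{itemize}

\begin{thm}
\label{Lift}
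Let $c,e\geq0$ and $c+e=N+1$. For every $\alpha\in\pi_0\,\MGL\{c\}_X[P]$, the Chern cycle $z(\alpha)$ lies in the image of
$$\CH_0(X)\otimes L_e\to\CH_0(X)\otimes\ZZ[b]_e.$$
\end{thm}
\proof
Write $\CH_0(X)$ as a sum of groups of the forms $\ZZ/p^r$ and $\ZZ$, and consider each summand separately. The projection onto a summand $\ZZ/n$ comes from a split cover. By Theorem \ref{Key}, the component of $z(\alpha)$ in $\ZZ[b]_e/n$ is killed by every linear form to $\ZZ/n$ which kills $L_e$. By duality for finite $\ZZ/n$-modules, it lies in the image of $L_e$.

For a summand $\ZZ$, the same argument places the component in $L_e+p^r\ZZ[b]_e$ for all $p$ and $r$. Since $L_e$ has finite index, the component lies in $L_e$.
\qed

\subsection{The main theorem}

Let $R$ be the graded ring of integer polynomials in the Chern classes of a stable bundle $T$ and of bundles $V_1,\ldots,V_s$ of ranks $r_i$. Let
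$$\Omega=\MU_{2d}\left(\textstyle\prod_iBU(r_i)\right).$$
Evaluation of Chern numbers maps $\Omega$ to $R_d^\vee=\Hom(R_d,\ZZ)$.

Let $c_J$ run over the monomials in the cobordism Chern classes of the $V_i$, of degree $|J|\leq d$. The class $h(c_J)$ is given by a universal series in ordinary Chern classes and the $b_i$, the same for $\MU$ as for $\MGL$. It is the corresponding ordinary monomial, plus terms of higher degree in the Chern classes of the $V_i$. By triangularity, the coefficients of $b^I$ in $h(c_J)\,b(-T)$, for $|I|+|J|=d$, form a basis of $R_d$. This basis identifies
$$R_d^\vee=\bigoplus_J\ZZ[b]_{d-|J|}.$$
The $L$-module $\MU_\ast(\prod_iBU(r_i))$ is free on a basis dual to the monomials in cobordism Chern classes. Hence the image of $\Omega$ is $\bigoplus_JL_{d-|J|}$.

The group $\Omega$ is generated by products of projective spaces and Milnor hypersurfaces, carrying sums of line bundles. These \defined{standard generators} are smooth and projective over $\ZZ$, and their bundles are defined over $\ZZ$.

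\proof[Proof of the Main Theorem]
Assume (1). Then $Q$ is divisible by $m$ on the standard generators, hence on $\Omega$. The homomorphism $Q'\mapsto Q'[X]$ is an element of $\CH_0(X)\otimes R_d^\vee$. By \eqref{ChernFormula}, its $J$-component is the Chern cycle $z(c_J\cdot[X])$. By Theorem \ref{Lift}, it is therefore the image of an element
$$\sum_kz_k\otimes w_k\in\CH_0(X)\otimes\Omega.$$
Hence $Q[X]=\sum_kQ[w_k]\cdot z_k$ lies in $m\cdot\CH_0(X)$.

Conversely, assume (2). Apply it to the reductions modulo $2$ of the standard generators, and take degrees over $\FF_2$. It follows that $Q$ is divisible by $m$ on $\Omega$, which gives (1).
\qed

\subsection{Specific cases}

Table \ref{Low} lists the congruences for the tangent bundle in low dimensions, taken from Hirzebruch \cite{Hirzebruch}. Each of them now holds in $\CH_0(X)$. The first row is Hecke's theorem, which was not used in the proof.

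\begin{table}[!htbp]
\begin{tabular}{c|l|c}
$d$ & $Q$ & $m$\\ \hline\hline
1 & $c_1$ & 2\\
2 & $c_1^2+c_2$ & 12\\
3 & $c_1c_2$ & 24\\
3 & $c_1^3$, \ $c_3$ & 2\\
4 & $-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4$ & 720\\
4 & $2c_1^4+c_1^2c_2$ & 12\\
4 & $c_1c_3-2c_4$ & 4
\end{tabular}
\medskip
\caption{Polynomials with $Q[X]\in m\cdot\CH_0(X)$, for $X$ of Krull dimension $d$.}
\label{Low}
\end{table}

\begin{corollary}
Let $\OO$ be the ring of integers in a number field, and let $g\colon X\to\Spec(\OO)$ be a projective semistable curve, with $X$ regular and connected. Let $\omega$ be the relative dualizing sheaf, and let $\delta$ be the sum of the singular points of the fibres. Then $c_1(\omega)^2+\delta\in12\cdot\CH_0(X)$.
\end{corollary}
\proof
Write $K=c_1(\omega)$, and let $\mathfrak d$ be the class of the different of $\OO$. The sheaf $\Omega^1_{X/\OO}$ is the tensor product of $\omega$ with the ideal of the reduced set of nodes, so its total Chern class is $1+K+\delta$. The dual of $T_X$ therefore has total Chern class $(1+K+\delta)(1+g^\ast\mathfrak d)$. Since $(g^\ast\mathfrak d)^2=0$,
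$$(c_1^2+c_2)[X]=K^2+\delta+3K\cdot g^\ast\mathfrak d.$$
The left side is divisible by $12$. By the case $d=1$, we may write $\mathfrak d=2\mathfrak a$, and we may represent $\mathfrak a$ by primes of good reduction. Then $K\cdot g^\ast\mathfrak a$ is a combination of canonical classes of smooth curves over finite fields, and these are even by the case $d=1$ again. So $3K\cdot g^\ast\mathfrak d$ is divisible by $12$ as well.
\qed

\appendix

\section{The split topology}

The topology below is a version of those used by Zink \cite{Zink} and Scheiderer \cite{Scheiderer}. Let $V$ be a scheme of finite type over $\ZZ$.

\begin{definition}
In the \defined{split topology} on \'etale $V$-schemes of finite type, a family $\{U_i\to U\}$ is a covering if it is jointly surjective, and the maps $U_i(\RR)\to U(\RR)$ are jointly surjective too.
\end{definition}

Geometric points and real points of $V$ define points of this site. They form a conservative family, since they detect coverings. Hence equivalences of (hypercomplete) sheaves can be checked on these stalks.

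\subsection{Descent}

\begin{lemma}
\label{Descent}
Let $A$ be a $C_2$-spectrum. On smooth $S$-schemes, $U\mapsto\Map(U(\CC)_+,A)^{hC_2}$ is an \'etale sheaf, and $U\mapsto\Map(U(\CC)_+,A)^{C_2}$ is a sheaf for the split topology.
\end{lemma}
\proof
A surjective local homeomorphism has local sections, so its target is the homotopy colimit of its \v Cech nerve. For an \'etale covering this applies to complex points. For a split covering it applies also to real points, and so the colimit is one of genuine $C_2$-spaces. This gives \v Cech descent. If $A$ is bounded above then so are the two sheaves, and they are hypercomplete. The general case follows by taking the limit over the Postnikov tower of $A$.
\qed

\subsection{Products with supports}

Recall the summand $B$ of $\Sigma^\infty BG$ from \S\ref{CobSheaf}.

\begin{lemma}
\label{Product}
Let $X\subset P$ be closed, and let $\chi$ be a split cover of $X$. Let $E$ be a presheaf of spectra on \'etale $P$-schemes, let $\sheaf G$ be a sheaf for the split topology, and let $E\wedge B\to\sheaf G$ be a map. There is a homomorphism
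$$\pi_0E_X[P]\to\pi_0\sheaf G_X[P],\qquad\alpha\mapsto\alpha\cdot\chi,$$
natural in $(E,\sheaf G)$ and compatible with restricting $\chi$ to a closed subset which supports $\alpha$. For $E=\HH\{q\}$ and the map to $\Lambda(q)[2q+1]$ given by $\beta$, it is the cup product with $\chi\in H^1(X,\ZZ/n)$.
\end{lemma}
\proof
We work with sheaves for the split topology. Write $\mathbf 1$ for the constant sphere spectrum, $i\colon X\to P$ for the inclusion, and $\mathbf 1_X$ for the cofibre of $\Sigma^\infty_+(P\smallsetminus X)\to\mathbf 1$. Maps out of $\mathbf 1_X$ are sections with support in $X$.

An \'etale neighborhood of a geometric or real point of $X$ is refined by the restriction of such a neighborhood in $P$. So $i_\ast$ preserves the stalks at points of $X$, and gives zero stalks elsewhere. It follows that the natural maps $\mathbf 1_X\to i_\ast\mathbf 1$ and $\mathbf 1_X\wedge B\to i_\ast B$ are equivalences.

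The torsor $\chi$ is trivialized by its own total space, which is a split covering of $X$. Thus it defines a section of the constant sheaf $BG$ on $X$, and hence a map $\mathbf 1\to B$. Applying $i_\ast$ gives a map $\mathbf 1_X\to\mathbf 1_X\wedge B$. On the other hand, $\alpha$ gives a map from $\mathbf 1_X$ to the sheafification $E^+$ of $E$. Define $\alpha\cdot\chi$ to be the composite
$$\mathbf 1_X\to\mathbf 1_X\wedge B\xrightarrow{\alpha\wedge B}E^+\wedge B\to\sheaf G.$$
It is additive in $\alpha$, and natural. For $X'\subset X$, the first arrow commutes with $\mathbf 1_X\to\mathbf 1_{X'}$, which gives the compatibility with supports. Finally, the composite $\mathbf 1\to B\to\ZZ/n[1]$ is the cohomology class of $\chi$, which gives the last assertion.
\qed

\end{document}
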